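\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\orb}{\mathbb{O}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}

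\title[Spectra of Arthur type]{Spectra of Arthur type and Clozel's conjecture for the general linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a $p$-adic field. For any smooth, geometrically irreducible $GL_n$-variety $X$ we prove that the spectrum of $L^2(X(F))$ consists of representations of Arthur type with a single $SL(2)$-type, which is read off from the geometry of $X$. We prove the same for the restriction of a representation of Arthur type along any homomorphism of products of general linear groups, and for its induction along any embedding. This is Clozel's conjecture for these groups.
\end{abstract}

\maketitle

\section{Introduction}

The local components of square integrable automorphic forms on $GL_n$ are expected to lie in a small part of the unitary dual, the representations of Arthur type. Burger and Sarnak showed that the automorphic spectrum is stable under restriction and induction \cite{BS}, so this expectation has purely local consequences. Clozel examined them in \cite{Cl}. He was led to conjecture that the restriction or the induction of an unramified representation of Arthur type involves only one $SL(2)$-type, and that it depends only on the $SL(2)$-type one starts with. For $GL_n$, Venkatesh treated Levi subgroups and tensor products \cite{Ve}; see also \cite{LR}. A related prediction for the $L^2$-spectrum of a spherical variety was made by Sakellaridis and Venkatesh \cite[\S16.2]{SV}.

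The present work proves Clozel's conjecture for all homomorphisms between products of general linear groups over a $p$-adic field. Ramified representations are included and no form of the Ramanujan conjecture is assumed. We also determine the $SL(2)$-type of the $L^2$-spectrum of a $GL_n$-variety, spherical or not, and show that no complementary series occurs in it.

We first fix some notation. Let $F$ be a finite extension of $\mathbb{Q}_p$, with ring of integers $\oo$, uniformizer $\varpi$ and residue field of order $q$. When no confusion can arise, an $F$-group and its group of $F$-points are denoted by the same letter. The \emph{spectrum} of a unitary representation is the set of irreducible unitary representations weakly contained in it.

Write $\times$ for normalized parabolic induction and $\pi[\alpha]=\abs{\det}^\alpha\pi$. If $\delta$ is an irreducible, unitary, square integrable representation of $GL_d(F)$ and $t\ge1$, the Speh representation $U(\delta,t)$ is the unique irreducible subrepresentation of
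\[
\delta[\tfrac{1-t}2]\times\delta[\tfrac{3-t}2]\times\cdots\times\delta[\tfrac{t-1}2].
\]

\begin{definition}
A representation of $GL_n(F)$ is of \emph{Arthur type} if it has the form $U(\delta_1,t_1)\times\cdots\times U(\delta_k,t_k)$. If $\delta_i$ is a representation of $GL_{d_i}(F)$, its \emph{$SL(2)$-type} is the partition of $n$ obtained by listing each $t_i$ exactly $d_i$ times. We say that the $SL(2)$-type is $L$ if $L$ is a standard Levi subgroup whose block sizes form this partition. For a product of general linear groups these notions are defined factor by factor.
\end{definition}

We state the results first for varieties and then for restriction and induction.

\subsection{The case of a variety}
Let $G$ be a split connected reductive $F$-group with Borel subgroup $B=TU$, and let $K=G(\oo)$. By a \emph{$G$-variety} we mean a smooth, geometrically irreducible $F$-variety $X$ with an action of $G$. The group $G(F)$ acts unitarily on the space $L^2(X)$ of square integrable half-densities on $X(F)$.

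\begin{definition}
The elements of $G(\bar F)$ that preserve each $B$-orbit in general position in $X$ form a standard parabolic subgroup $P(X)$. Its standard Levi subgroup is denoted by $L(X)$.
\end{definition}

\begin{theorem}\label{thm:variety}
Let $G$ be a product of general linear groups and let $X$ be a $G$-variety. Every representation in the spectrum of $L^2(X)$ is of Arthur type, with $SL(2)$-type $L(X)$.
\end{theorem}

Half of the proof is an estimate valid for every split group. For a standard parabolic subgroup $P=LU_P$ let $\Lambda_L=L^2(G/P)$, and let $\Xi_L$ be the matrix coefficient of its positive $K$-fixed unit vector. Thus $\Xi_T$ is Harish-Chandra's function and $\Xi_G=1$.

\begin{theorem}\label{thm:decay}
Let $G$ be split, connected and reductive, and let $X$ be a $G$-variety. If $v,v'\in L^2(X)$ are fixed by an open subgroup $K'$ of $K$ then
\[
\abs{\sprod{gv}{v'}}\le [K:K']^2\,\|v\|\,\|v'\|\ \Xi_{L(X)}(g),\qquad g\in G(F).
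\]
In particular, $L^2(X)$ is tempered if $U$ acts generically freely on $X$.
\end{theorem}

\subsection{The case of restriction and induction}
Our main result is the following.

\begin{theorem}\label{thm:clozel}
Let $G$ and $G'$ be products of general linear groups over $F$. Let $P'$ be a standard parabolic subgroup of $G'$ with Levi subgroup $L'$, and let $\pi'$ be a representation of $G'(F)$ of Arthur type, with $SL(2)$-type $L'$.
\begin{enumerate}
\item Let $\phi:G\to G'$ be an $F$-homomorphism and regard $X=G'/P'$ as a $G$-variety. Every representation in the spectrum of $\pi'\circ\phi$ is of Arthur type, with $SL(2)$-type $L(X)$.
\item Let $G'\hookrightarrow G$ be a closed embedding over $F$ and let $X=G/P'$. Every representation in the spectrum of the unitarily induced representation $\Ind_{G'(F)}^{G(F)}\pi'$ is of Arthur type, with $SL(2)$-type $L(X)$.
\end{enumerate}
In both cases the resulting $SL(2)$-type depends on $\pi'$ only through its $SL(2)$-type.
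\end{theorem}

Tensor products are the case of the diagonal map $G\to G\times G$. The type in the first part can be computed from a finite dimensional branching problem. Choose a dominant weight $\omega$ of $G'$ whose centralizer is $L'$. Then the simple roots of $L(X)$ are those orthogonal to all highest weights of $G$ that occur in the representations of $G'$ of highest weight $k\omega$, $k\ge 1$ (cf.\ \cite[\S\S2--3]{Kn2}). For $GL_n\subset GL_{n+1}$ the interlacing rule gives Venkatesh's answer: subtract $1$ from every part and complete with parts equal to $1$. For the exterior square $GL_{2k}\to GL_N$, $k\ge2$, the type $(N-1,1)$ goes to $(2,\dots,2)$.

\subsection{Some background on the study of $SL(2)$-types}
The statements of Theorem \ref{thm:clozel} for Levi subgroups and tensor products are the subject of \cite{Ve,LR}. To our knowledge they were open for general homomorphisms. For spherical $X$, Theorem \ref{thm:variety} is part of the conjecture of \cite{SV}, and it was known for particular spaces through explicit Plancherel formulas; see for example \cite{SV,LO,Mu}. For real groups, Benoist and Kobayashi characterized the tempered homogeneous spaces \cite{BK1,BK2,BK4}, and Harris and Oshima described the support of the Plancherel measure asymptotically \cite{HO}.

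Our starting point is the method by which Offen and Sayag attached a Klyachko model to every unitary representation of $GL_n(F)$ \cite{OS}. It rests on the fact that the highest derivative of a product of twisted Speh representations $U(\delta_i,t_i)[\alpha_i]$ is again such a product, with every $t_i$ lowered by one, whatever the exponents $\alpha_i$ are. When this is iterated and combined with \cite{MW}, it turns the $SL(2)$-type into a nilpotent orbit. That orbit is constrained by the moment map of $X$, in the manner of Howe's wave front sets \cite{Ho}. We obtain a \emph{lower} bound for the $SL(2)$-type of any $\pi$ in the spectrum.

Theorem \ref{thm:decay} gives an \emph{upper} bound for the length of the Langlands exponent of $\pi$. The two bounds can hold together only if both are equalities and all the $\alpha_i$ vanish.

The proof of Theorem \ref{thm:decay} uses the norm argument of Cowling, Haagerup and Howe \cite{CHH}. It follows \cite{BK1,BK2} in reducing a volume estimate to an inequality between sums of weights. For $L=T$ this inequality is contained in \cite{BK4}. We prove it for every $L$ by applying the hyperplane section argument of Mirkovi\'c and Vilonen \cite{MV} to an orbit of a subgroup in the affine Grassmannian.

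\begin{remark}
The conjecture of \cite{SV} also predicts that the tempered part of the parameter factors through the dual group of $X$. We do not address this. For groups other than products of general linear groups we prove only Theorem \ref{thm:decay}, and not Clozel's conjecture.
\end{remark}

\section{Bounds for matrix coefficients}\label{sec:decay}

In this section $G$ is any split connected reductive group. Lie algebras are denoted by gothic letters, and $\g$ is identified with its dual by an invariant form. We need two results on the geometry of $G$-varieties. The first is the local structure theorem \cite[Theorem 2.3 and Proposition 2.4]{Kn2}. The second follows from the description of the image of the moment map in \cite[Satz 5.4]{Kn1}. See also \cite[\S\S4, 7, 8]{Ti}.

\begin{theorem}[Knop]\label{thm:knop}
Let $X$ be a $G$-variety and write $P(X)=LU_P$. The following holds over $\bar F$.
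\begin{enumerate}
\item There is an $L$-stable subvariety $Z\subset X$, on which the derived group of $L$ acts trivially, such that the action map $U_P\times Z\to X$ is an open immersion.
\item For every $x\in X$ the annihilator $\g_x^\perp$ of the stabilizer $\g_x$ is contained in the closed cone
\[
\cone_L=\overline{\Ad(G)\mathfrak z(\mathfrak l)}=\Ad(G)(\mathfrak z(\mathfrak l)+\uu_P),
\]
where $\mathfrak z(\mathfrak l)$ is the center of $\mathfrak l$.
\end{enumerate}
\end{theorem}

By the first part, the stabilizer in $U$ of a point of $Z$ is $U\cap L$. This will reduce Theorem \ref{thm:decay} to a statement about subgroups. Call a unitary representation $\Pi$ of $G(F)$ \emph{$L$-tempered} if
\[
\|\Pi(f)\|\le\|\Lambda_L(\abs f)\|\qquad\text{for all }f\in C_c^\infty(G(F)).
\]
This property passes to direct integrals and to weakly contained representations.

\begin{theorem}\label{thm:subgroup}
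Let $L$ be a standard Levi subgroup and $H$ an $F$-subgroup of $G$. Assume that $gHg^{-1}\cap U\subset L$ for some $g\in G(\bar F)$. Then $L^2(G(F)/H(F))$ is $L$-tempered.
\end{theorem}

Theorems \ref{thm:subgroup} and \ref{thm:decay} are proved in \S\ref{ss:proofdecay}, after two preparatory subsections.

\subsection{Spherical functions and $L$-tempered representations}
Let $W$ be the Weyl group, and let $\rho$ and $\rho_L$ be the half sums of the positive roots of $G$ and of $L$. Fix a $W$-invariant Euclidean norm on $X_*(T)\otimes\mathbb R$ and the dual norm on $X^*(T)\otimes\mathbb R$. For a cocharacter $\lambda$ put $\varpi^\lambda=\lambda(\varpi)$. The Haar measures on $G$ and on unipotent subgroups give volume one to the intersection with $K$.

Let $f$ be compactly supported and bi-$K$-invariant. Its constant term along a standard parabolic subgroup $Q=MN$ is
\[
f^Q(m)=\delta_Q^{1/2}(m)\int_N f(mn)\,dn,\qquad m\in M.
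\]
For $\nu\in X^*(T)\otimes\mathbb R$, the spherical function $\varphi_\nu$ satisfies
\begin{equation}\label{eq:satake}
\int_G f(g)\varphi_\nu(g)\,dg=\sum_{\lambda\in X_*(T)}f^B(\varpi^\lambda)\,q^{-\sprod\nu\lambda}.
\end{equation}
It depends only on the $W$-orbit of $\nu$. We have $-\rho_L\in W\rho_L$ and $\Xi_L=\varphi_{\rho_L}$.

The next lemma is proved as in \cite{CHH}, where $L=T$.

\begin{lemma}\label{lem:chh}
Let $\Pi$ be a unitary representation of $G(F)$.
\begin{enumerate}
\item If $\abs{\sprod{\Pi(g)v}{v}}\le C_v\,\Xi_L(g)$ for a dense set of vectors $v$, then $\Pi$ is $L$-tempered.
\item If $\Pi$ is $L$-tempered and $v,v'$ are fixed by an open subgroup $K'\subset K$, then
$\abs{\sprod{\Pi(g)v}{v'}}\le[K:K']^2\|v\|\|v'\|\,\Xi_L(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v$ as in the first part and $k\ge1$ we have
\[
\sprod{\Pi(f^**f)^kv}{v}\le C_v\int_G(\abs f^**\abs f)^{*k}\,\Xi_L\le C_v\|\Lambda_L(\abs f)\|^{2k}.
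\]
Hence the spectral measure of $v$ for the positive operator $\Pi(f^**f)$ is supported in $[0,\|\Lambda_L(\abs f)\|^2]$. These $v$ are dense, and the first part follows.

For the second part let $e_K$ and $e_{K'}$ be the invariant probability measures, and let $\delta_g$ be the point mass at $g$. Then
\[
0\le e_{K'}*\delta_g*e_{K'}\le[K:K']^2\,e_K*\delta_g*e_K .
\]
Since $\Lambda_L$ preserves positivity, $\|\Lambda_L(f)\|$ is monotone in $f\ge0$. The space of $K$-fixed vectors of $\Lambda_L$ is a line, so $\|\Lambda_L(e_K*\delta_g*e_K)\|=\Xi_L(g)$. Now apply the definition to $f=e_{K'}*\delta_g*e_{K'}$.
\end{proof}

\subsection{A dimension estimate in the affine Grassmannian}
Let $Y$ be a cocharacter of an algebraic group, and let $V$ be a representation of the group with $Y$-weight spaces $V_j$. Set
\[
d_V(Y)=\frac12\sum_{j\in\mathbb Z}\abs j\dim V_j .
\]
If the group has no non trivial characters then $\det V$ is trivial, and so $d_V(Y)=\sum_{j>0}j\dim V_j$.

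In this subsection we work over $\bar F$, which we identify with $\cc$ as an abstract field.

\begin{proposition}\label{prop:ineq}
Let $H\subset G$ be a connected subgroup with no non trivial characters, such that $H\cap U\subset L$. Let $Y$ be a cocharacter of $H$ and let $\lambda\in X_*(T)$ be its dominant $G$-conjugate. Then
\[
d_\h(Y)\le\sprod\rho\lambda+\max_{w\in W}\sprod{w\rho_L}{\lambda}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal K=\cc((z))$ and $\mathcal R=\cc[[z]]$. Let $\Gr=G(\mathcal K)/G(\mathcal R)$, with base point $o$. For $\mu\in X_*(T)$ put $\Gr^\mu=G(\mathcal R)z^\mu o$ and $S_\mu=U(\mathcal K)z^\mu o$. The $S_\mu$ form a partition of $\Gr$ into locally closed subsets. We use the following facts \cite[Proposition 3.1 and Theorem 3.2]{MV}.
\begin{itemize}
\item[(a)] $\overline{S_\mu}=\bigcup_{\eta\le\mu}S_\eta$, and $\overline{S_\mu}\setminus S_\mu$ is a hyperplane section of $\overline{S_\mu}$ in a projective embedding of $\Gr$.
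\item[(b)] If $\eta$ is dominant and $S_\mu\cap\overline{\Gr^\eta}$ is not empty, then $\mu\le\eta$ and the intersection has dimension $\sprod\rho{\eta+\mu}$.
\end{itemize}

The image of $Y$ lies in a Levi subgroup $S$ of $H$, and $S$ is semisimple. Both sides of the inequality are homogeneous in $Y$, so we may assume that $Y$ lies in the coroot lattice of $S$. Let $D$ be the closure in $\Gr$ of the orbit $H(\mathcal R)z^Yo$. It is an irreducible subvariety of $\overline{\Gr^\lambda}$, and
\[
\dim D=\dim\ \h(\mathcal R)/\bigl(\h(\mathcal R)\cap\Ad(z^Y)\h(\mathcal R)\bigr)=d_\h(Y).
\]
It contains $o$, because the closure of $S(\mathcal R)z^Yo$ does.

We first show that
\begin{equation}\label{eq:cut}
\dim D\le\sprod\rho\lambda+\dim(D\cap S_0).
\end{equation}
We construct irreducible closed subvarieties $D=D_0\supset D_1\supset\cdots$, all containing $o$. Given $D_i$, let $\mu_i$ be such that $D_i\cap S_{\mu_i}$ is dense in $D_i$. Since $o\in D_i$, (a) gives $\mu_i\ge0$. If $\mu_i=0$ we stop. Otherwise $o$ lies in $D_i\setminus S_{\mu_i}$, which is a proper hyperplane section of $D_i$. Let $D_{i+1}$ be an irreducible component of this section that passes through $o$. Then $\dim D_{i+1}=\dim D_i-1$ and $\mu_{i+1}<\mu_i$. Each step lowers $\sprod\rho{\mu_i}$ by at least one, and $\mu_0\le\lambda$. So the construction stops after at most $\sprod\rho\lambda$ steps, which proves \eqref{eq:cut}.

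Next we show that
\begin{equation}\label{eq:inL}
D\cap S_0\subset(U\cap L)(\mathcal K)\,o.
\end{equation}
As $H$ has no characters, Chevalley's theorem provides a representation $V$ of $G$ and a vector $v\in V$ with stabilizer $H$. The condition $g^{-1}v\in V(\mathcal R)$ defines a closed subset of $\Gr$. It contains $H(\mathcal K)o$, and therefore $D$. Suppose that $uo\in D$ with $u\in U(\mathcal K)$, so that $u^{-1}v\in V(\mathcal R)$. The orbit $Uv$ of the unipotent group $U$ is closed in $V$, hence $u^{-1}v$ is an $\mathcal R$-point of this orbit. The map $U\to Uv$ is smooth and surjective, so $u^{-1}v=u_0v$ for some $u_0\in U(\mathcal R)$. Thus $uu_0\in(U\cap H)(\mathcal K)\subset(U\cap L)(\mathcal K)$, and \eqref{eq:inL} follows.

Finally, $L(\mathcal K)o\cap\overline{\Gr^\lambda}$ is a finite union of orbits $L(\mathcal R)z^\eta o$, where $\eta$ is $L$-dominant and lies in the convex hull of $W\lambda$. By (b) for the group $L$, such an orbit meets $(U\cap L)(\mathcal K)o$ in dimension at most $\sprod{\rho_L}{\eta}$. This number is at most $\max_w\sprod{w\rho_L}\lambda$. Together with \eqref{eq:cut} and \eqref{eq:inL}, this proves the proposition.
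\end{proof}

\subsection{Proof of Theorems \ref{thm:subgroup} and \ref{thm:decay}}\label{ss:proofdecay}
Let $H$ be as in Theorem \ref{thm:subgroup}. Let $H_1$ be the inverse image in the identity component $H^\circ$ of the derived group of its reductive quotient. Then $H_1$ is a connected normal $F$-subgroup of $H$ with no non trivial characters over $\bar F$. The group $H(F)/H_1(F)$ is virtually abelian, hence amenable. By continuity of induction, $L^2(G(F)/H(F))$ is weakly contained in $L^2(G(F)/H_1(F))$. We may therefore assume that $H=H_1$. In particular $H(F)$ is unimodular. The main step is the following.

\begin{proposition}\label{prop:volume}
There is a constant $C$ such that
\[
\int_H f(h)\,dh\le C\int_G f(g)\,\Xi_L(g)\,dg
\]
for all compactly supported bi-$K$-invariant functions $f\ge0$.
\end{proposition}

\begin{proof}
The implied constants below do not depend on $f$. Write $H=S\ltimes R$ over $F$, with $S$ semisimple and $R$ unipotent. By \cite{BT} there is a parabolic $F$-subgroup $Q$ that contains $H$ and whose unipotent radical $N$ contains $R$. Since the characteristic is zero, $S$ lies in a Levi $F$-subgroup $M$ of $Q$.

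We may conjugate $H$ by $g_0\in G(F)$. Indeed, $f(g_0\,\cdot\,g_0^{-1})$ is bounded by a constant times $1_{Kg_0^{-1}K}*f*1_{Kg_0K}$, and integration against $\Xi_L$ is multiplicative for convolution. We may thus assume that $Q=MN$ is standard and that a maximal split torus $A$ of $S$ lies in $T$.

By the Cartan decomposition there is a compact subset $\Omega\subset S(F)$ such that
\begin{equation}\label{eq:cartan}
S(F)=\bigcup_{Y\in X_*(A)}\Omega\varpi^Y\Omega,\qquad \vol(\Omega\varpi^Y\Omega)\ll q^{d_{\mathfrak s}(Y)}.
\end{equation}

We first compare the integrals of $f$ over $R$ and over $N$. Multiplying $R$ by the terms of the upper central series of $N$, we get $S$-stable subgroups
\[
R=R_0\subset R_1\subset\cdots\subset R_k=N.
\]
Each $R_i$ is normal in $R_{i+1}$, and $V_i=R_{i+1}/R_i$ is a vector space on which $S$ acts linearly. Put $f_i(x)=\int_{R_i}f(xr)\,dr$. For $i<k$, the restriction of $f_i$ to $S\ltimes R_{i+1}$ is a function on $S\ltimes V_i$. It is invariant on both sides under $R_{i+1}\cap K$, hence under a lattice $\Gamma_i\subset V_i$ independent of $f$. For $s\in S$ it follows that
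\[
f_{i+1}(s)\asymp\int_{V_i}f_i(sv)\,dv\ge\vol(s^{-1}\Gamma_i+\Gamma_i)\,f_i(s).
\]
If $s\in\Omega\varpi^Y\Omega$ then $\vol(s^{-1}\Gamma_i+\Gamma_i)\asymp q^{d_{V_i}(Y)}$. The character $\delta_Q$ is trivial on $S$. Multiplying the inequalities we obtain
\begin{equation}\label{eq:RtoN}
\int_Rf(sr)\,dr\ll q^{d_{\mathfrak r}(Y)-d_\nn(Y)}f^Q(s),\qquad s\in\Omega\varpi^Y\Omega .
\end{equation}

There is a constant $c$ such that every $s\in\Omega\varpi^Y\Omega$ lies in a double coset $(K\cap M)\varpi^\lambda(K\cap M)$ with $\lambda\in X_*(T)$ and $\|\lambda-Y\|\le c$. So \eqref{eq:cartan} and \eqref{eq:RtoN} give
\[
\int_Hf\ll\sum_{Y\in X_*(A)}q^{d_\h(Y)-d_\nn(Y)}\sum_{\|\lambda-Y\|\le c}f^Q(\varpi^\lambda).
\]
Apply Proposition \ref{prop:ineq} to a suitable $G(\bar F)$-conjugate of $H$. The value of $\rho$ on the dominant conjugate of $Y$ is $\frac12d_\g(Y)=\frac12d_\mm(Y)+d_\nn(Y)$. Therefore
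\[
d_\h(Y)-d_\nn(Y)\le\tfrac12d_\mm(Y)+\max_{w\in W}\sprod{w\rho_L}Y.
\]
The right hand side is a Lipschitz function on $X_*(T)$, and consequently
\begin{equation}\label{eq:almost}
\int_Hf\ll\sum_{w\in W}\ \sum_{\lambda\in X_*(T)}q^{\frac12d_\mm(\lambda)+\sprod{w\rho_L}\lambda}f^Q(\varpi^\lambda).
\end{equation}

We claim that
\[
q^{\frac12d_\mm(\lambda)}f^Q(\varpi^\lambda)\le f^B(\varpi^\lambda).
\]
Both sides are invariant under the Weyl group of $M$, so we may take $\lambda$ to be $M$-dominant. Then
\[
f^B(\varpi^\lambda)=q^{-\frac12d_\mm(\lambda)}\int_{U\cap M}f^Q(\varpi^\lambda u)\,du.
\]
The integrand equals $f^Q(\varpi^\lambda)$ on $\varpi^{-\lambda}(U\cap M\cap K)\varpi^\lambda$, a set of volume $q^{d_\mm(\lambda)}$. This proves the claim. By \eqref{eq:satake}, the right hand side of \eqref{eq:almost} is now at most $\abs W\int_Gf\,\Xi_L$.
\end{proof}

Let $v\in C_c(G(F)/H(F))$. There is a compactly supported bi-$K$-invariant function $\beta\ge0$ such that $\abs{v(x)}\le\int_H\beta(xh)\,dh$ for all $x$. Unfolding, we find
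\[
\abs{\sprod{gv}v}\le\int_Hf_g(h)\,dh,\qquad\text{where}\quad f_g(y)=\int_G\beta(x)\beta(g^{-1}xy)\,dx .
\]
The function $f_g$ is non negative and bi-$K$-invariant. The functional equation of the spherical function gives
\[
\int_Gf_g\,\Xi_L=\Bigl(\int_G\beta\,\Xi_L\Bigr)^2\Xi_L(g).
\]
Theorem \ref{thm:subgroup} follows from Proposition \ref{prop:volume} and Lemma \ref{lem:chh}(1).

Now let $X$ be a $G$-variety, let $L=L(X)$ and let $Z$ be as in Theorem \ref{thm:knop}. The set $G\cdot Z$ is open and dense in $X$, so it contains almost every point of $X(F)$. The stabilizer of such a point satisfies the hypothesis of Theorem \ref{thm:subgroup}. The $G(F)$-orbits in $X(F)$ are locally closed \cite[\S6]{BZ}, hence $L^2(X)$ is a direct integral of the $L^2$-spaces of the orbits. It is therefore $L$-tempered, and Lemma \ref{lem:chh}(2) gives the inequality of Theorem \ref{thm:decay}. If $U$ acts generically freely then $L=T$, and this inequality implies temperedness \cite{CHH}. The proof of Theorem \ref{thm:decay} is complete.

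\section{The $SL(2)$-type of the spectrum}

From now on $G$ is a product of general linear groups. We use the trace form on $\g$ and the standard norm on $X^*(T)\otimes\mathbb R=\mathbb R^n$. Classification results are stated for $GL_n$ and applied factor by factor. Matrix coefficients of an irreducible representation are always taken at smooth vectors.

\subsection{The unitary dual and its exponents}
We recall the part of \cite[Theorem D]{Ta} that we need.

\begin{theorem}[Tadi\'c]
Every irreducible unitary representation of $GL_n(F)$ can be written, uniquely up to order, as
\begin{equation}\label{eq:tadic}
\pi=U(\delta_1,t_1)[\alpha_1]\times\cdots\times U(\delta_k,t_k)[\alpha_k],
\end{equation}
where $\delta_i$ is a unitary square integrable representation of $GL_{d_i}(F)$ and $-\frac12<\alpha_i<\frac12$. Every such product with all $\alpha_i=0$ is irreducible and unitary.
\end{theorem}

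Let $L_\pi$ be a standard Levi subgroup with $d_i$ blocks of size $t_i$ for each $i$. Let $\nu(\pi)\in\mathbb R^n$ be the vector of real exponents in the Langlands data of $\pi$, arranged in increasing order. Its entries are the numbers $\alpha_i+\frac{t_i+1}2-j$ for $1\le j\le t_i$, each repeated $d_i$ times. Hence
\begin{equation}\label{eq:norm}
\|\nu(\pi)\|^2=\|\rho_{L_\pi}\|^2+\sum_id_it_i\alpha_i^2 .
\end{equation}

\begin{lemma}\label{lem:exp}
Let $\pi$ be an irreducible unitary representation of $G$.
\begin{enumerate}
\item If $\pi$ is of Arthur type with $SL(2)$-type $L$, then its matrix coefficients are $O(\Xi_L)$.
\item If the matrix coefficients of $\pi$ are $O(\Xi_L)$, then $\|\nu(\pi)\|\le\|\rho_L\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu=\nu(\pi)$ and let $Q=MN$ be the standard parabolic subgroup such that $M$ is the centralizer of $\nu$. By the Langlands classification, $\pi$ embeds in $\Ind_Q^G(\tau[\nu])$ for a tempered representation $\tau$ of $M$.

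The matrix coefficients of $\tau$ are bounded by multiples of Harish-Chandra's function of $M$ \cite{CHH}. Writing a matrix coefficient of $\Ind_Q^G(\tau[\nu])$ as an integral over $K$, we see that it is $O(\varphi_\nu)$. In the first part $\nu\in W\rho_L$, so $\varphi_\nu=\Xi_L$.

For the second part let $Y$ be a cocharacter of the center of $M$ that is positive on the roots of $N$. By Frobenius reciprocity, $\varpi^Y$ has an eigenvalue of absolute value $q^{-\sprod{\rho+\nu}Y}$ on the unnormalized Jacquet module $\pi_N$. By Casselman's asymptotic formula \cite[\S4]{Ca}, $\pi$ has a matrix coefficient whose absolute value at $\varpi^{kY}$ is $q^{-k\sprod{\rho+\nu}Y}$ for all large $k$.

On the other hand, the constant term along $B$ of the characteristic function of $K\varpi^{kY}K$ is supported in the convex hull of $W(kY)$. So \eqref{eq:satake} and Harish-Chandra's estimate for $\varphi_0$ give, for some $d$,
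\[
\Xi_L(\varpi^{kY})\le q^{k\|\rho_L\|\|Y\|}\varphi_0(\varpi^{kY})\ll k^d\,q^{k\|\rho_L\|\|Y\|-k\sprod\rho Y}.
\]
Thus $-\sprod\nu Y\le\|\rho_L\|\|Y\|$. If $\nu\neq0$, we conclude by letting the direction of $Y$ tend to that of $-\nu$.
\end{proof}

\subsection{Derivatives and nilpotent orbits}
For a standard parabolic subgroup $P=LU_P$, let $\orb_L$ be the nilpotent orbit whose Jordan type is the transpose of the partition defined by $L$. It is the Richardson orbit of $P$. Thus $\overline{\orb}_L=\Ad(G)\uu_P$, and this is the set of nilpotent elements of $\cone_L$.

Fix a character $\psi$ of $F$ with conductor $\oo$. Put $\kk_j=\varpi^j\g(\oo)$ for $j\in\mathbb Z$, and $K_j=1+\kk_j$ for $j\ge1$. For a lattice $\jj\subset\g$ let $\jj^\vee$ be its annihilator under the pairing $\psi(\tr xy)$, so that $\kk_j^\vee=\kk_{-j}$. For large $j$ the exponential map is an isometry from $\kk_j$ onto $K_j$.

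The character of an irreducible representation $\pi$ has an expansion
\begin{equation}\label{eq:lce}
\Theta_\pi(\exp x)=\sum_\orb c_\orb(\pi)\,\hat\mu_\orb(x)
\end{equation}
in Fourier transforms of the invariant measures $\mu_\orb$ on nilpotent orbits. It holds for regular $x\in\kk_{j_0}$ if $j_0$ is large enough \cite{HC}. We call $x$ \emph{small} for $\pi$ if the eigenvalues of $\varpi^{-j_0}x$ are integral. Such an $x$ is conjugate to an element of $\kk_{j_0}$, so \eqref{eq:lce} holds for all regular small elements.

\begin{lemma}\label{lem:orbit}
Let $\pi$ be irreducible and unitary. Then $c_\orb(\pi)\ne0$ for $\orb=\orb_{L_\pi}$, and $c_\orb(\pi)=0$ unless $\orb\subset\overline\orb_{L_\pi}$.
\end{lemma}

\begin{proof}
The highest derivative of an irreducible representation of $GL_n(F)$ is irreducible, and the orders of the successive highest derivatives form a partition of $n$ \cite[\S8]{Ze}. By \cite[II.2]{MW}, completed by \cite{Va} when $p=2$, the orbit with this Jordan type is the unique maximal orbit with a non zero coefficient in \eqref{eq:lce}.

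By \cite[\S3.5]{OS}, for arbitrary real $\alpha_i$ the highest derivative of a product \eqref{eq:tadic} has order $d_1+\cdots+d_k$ and equals
\[
U(\delta_1,t_1-1)[\alpha_1-\tfrac12]\times\cdots\times U(\delta_k,t_k-1)[\alpha_k-\tfrac12],
\]
where the factors with $t_i=1$ are omitted. Iterating, we see that the $j$th order is $\sum_{i:\,t_i\ge j}d_i$. These numbers form the transpose of the partition defined by $L_\pi$.
\end{proof}

We use the lemma through the following formula. Let $\jj$ be a lattice of elements that are small for $\pi$, such that $J=\exp\jj$ is a compact open subgroup. Suppose that $\chi(\exp x)=\psi(\tr\xi x)$ is a character of $J$, where $\xi\in\g$. The exponential map preserves measures on $\jj$. Integrating \eqref{eq:lce} against $\bar\chi$, we find that the multiplicity of $\chi$ in $\pi$ is
\begin{equation}\label{eq:mult}
\sum_\orb c_\orb(\pi)\,\mu_\orb(\xi+\jj^\vee).
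\end{equation}
In particular, for unitary $\pi$,
\begin{equation}\label{eq:meets}
\text{if $\chi$ occurs in $\pi$ then $\xi+\jj^\vee$ meets $\overline\orb_{L_\pi}$.}
\end{equation}

For a nilpotent $e\in\g(\oo)$ and $m\ge1$, define a character of $K_{2m}$ by
\[
\chi_{e,m}(1+x)=\psi(\varpi^{-3m}\tr ex),\qquad x\in\kk_{2m}.
\]
For large $m$ we also have $\chi_{e,m}(\exp x)=\psi(\varpi^{-3m}\tr ex)$. We say that a unitary representation $\Pi$ \emph{detects} $e$ if $\chi_{e,m}$ occurs in $\Pi$ for all large $m$.

\begin{lemma}\label{lem:detect}
If $\pi$ is in the spectrum of $\Pi$, then $\Pi$ detects every $e\in\orb_{L_\pi}\cap\g(\oo)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:mult} with $\jj=\kk_{2m}$ and $\xi=\varpi^{-3m}e$. Then $\xi+\jj^\vee=\varpi^{-3m}(e+\kk_m)$. Nilpotent orbits are stable under scalars. For large $m$ this open set therefore meets $\orb_{L_\pi}$ and no other orbit in its closure. By Lemma \ref{lem:orbit}, $\chi_{e,m}$ occurs in $\pi$. The idempotent of $C_c^\infty(G)$ attached to $\chi_{e,m}$ is thus non zero on $\pi$, and by weak containment it is non zero on $\Pi$.
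\end{proof}

\subsection{A criterion for Arthur type}
We can now combine the two bounds.

\begin{theorem}\label{thm:criterion}
Let $\Pi$ be an $L$-tempered unitary representation of $G$. Assume that every nilpotent element detected by $\Pi$ lies in $\cone_L$. Then every representation in the spectrum of $\Pi$ is of Arthur type, with $SL(2)$-type $L$.
\end{theorem}

\begin{proof}
Let $\pi$ be in the spectrum and write it as in \eqref{eq:tadic}. By Lemma \ref{lem:detect} we have $\orb_{L_\pi}\subset\overline\orb_L$. Transposition reverses the dominance order, so in each factor of $G$ the partition of $L_\pi$ dominates that of $L$.

If $L$ has block sizes $n_1,n_2,\dots$ then $\|\rho_L\|^2=\frac1{12}\sum_j(n_j^3-n_j)$. As $x^3$ is strictly convex for $x\ge0$, this quantity is strictly increasing for the dominance order. Hence $\|\rho_{L_\pi}\|\ge\|\rho_L\|$, with equality only if the partitions agree.

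The representation $\pi$ is $L$-tempered. Lemma \ref{lem:chh}(2), Lemma \ref{lem:exp}(2) and \eqref{eq:norm} therefore give
\[
\|\rho_L\|^2\ge\|\nu(\pi)\|^2=\|\rho_{L_\pi}\|^2+\sum_id_it_i\alpha_i^2\ge\|\rho_L\|^2 .
\]
So the partitions agree and every $\alpha_i$ is zero.
\end{proof}

\subsection{Proof of Theorems \ref{thm:variety} and \ref{thm:clozel}}
In each case we verify the hypotheses of Theorem \ref{thm:criterion} with $L=L(X)$. The set $\cone_L(F)$ is a closed $\Ad(G)$-invariant cone. For the second hypothesis it thus suffices to show, for large $m$, that
\begin{equation}\label{eq:goal}
\text{if $\chi_{e,m}$ occurs in $\Pi$ then $\varpi^{-3m}e+\kk_{-2m}$ meets $\cone_L$.}
\end{equation}
Indeed, it then follows that $e\in\cone_L(F)+\kk_m$ for all large $m$. Note that if $\chi_{e,m}$ occurs in $\Pi$, it occurs in any dense $G$-stable space of smooth vectors.

\subsubsection*{Varieties}
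The representation $\Pi=L^2(X)$ is $L$-tempered by \S\ref{ss:proofdecay}. Suppose that a locally constant half-density transforms under $\chi_{e,m}$ and is non zero at $x\in X(F)$. The stabilizer of $x$ in $K_{2m}$ is compact, so it acts trivially on the fiber at $x$. Hence $\chi_{e,m}$ is trivial on this stabilizer, which contains $\exp(\kk_{2m}\cap\g_x)$. This means that $\varpi^{-3m}e\in\g_x^\perp+\kk_{-2m}$. Now \eqref{eq:goal} follows from Theorem \ref{thm:knop}(2), and Theorem \ref{thm:variety} is proved.

\subsubsection*{Restriction}
Let $\Pi=\pi'\circ\phi$ and $X=G'/P'$. Objects attached to $G'$ are marked with a prime. The function $\Xi_{L'}\circ\phi$ is a matrix coefficient of $L^2(X)$ at a vector fixed by an open subgroup of $G(F)$. By Theorem \ref{thm:decay} it is $O(\Xi_L)$. Lemma \ref{lem:exp}(1) and Lemma \ref{lem:chh}(1) show that $\Pi$ is $L$-tempered.

Take $m$ so large that $d\phi(\kk_{2m})\subset\kk'_m$ and the elements of $\kk'_m$ are small for $\pi'$. Let $v\ne0$ be a smooth vector of $\pi'$ that transforms under $\chi_{e,m}$, and choose $j\ge m$ such that $K'_j$ fixes $v$. Put
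\[
\jj=d\phi(\kk_{2m})+\kk'_j,\qquad J=\phi(K_{2m})K'_j=\exp\jj .
\]
For $x\in\kk_{2m}$ and $y\in\kk'_j$, the element $\exp(d\phi(x)+y)$ lies in $\phi(\exp x)K'_j$. It therefore acts on $v$ by $\psi(\varpi^{-3m}\tr ex)$. So the character of $J$ on $v$ corresponds to an additive character of $\jj$. By \eqref{eq:meets} this character is represented by some $\xi'\in\overline\orb_{L'}(F)$.

Let $\phi^*:\g'\to\g$ be the adjoint of $d\phi$. Then $\phi^*\xi'\in\varpi^{-3m}e+\kk_{-2m}$. Moreover $\xi'\in\Ad(g')\uu_{P'}$ for some $g'\in G'(\bar F)$, so $\phi^*\xi'$ annihilates the stabilizer in $\g$ of the point $g'P'\in X$. By Theorem \ref{thm:knop}(2) it lies in $\cone_L$. This proves \eqref{eq:goal}, and with it the first part of Theorem \ref{thm:clozel}.

\subsubsection*{Induction}
Let $\Pi=\Ind_{G'}^G\pi'$ and $X=G/P'$. We work with the dense space of functions $f$ on $G$ with values in the smooth vectors of $\pi'$ that satisfy $f(hg)=\pi'(h)f(g)$ for $h\in G'$, are right invariant under some $K_j$, and are supported on finitely many double cosets $G'g_iK_j$.

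Fix such an $f$. For each $i$ choose a smooth vector $u_i\in\Lambda_{L'}$ that is fixed by the compact group $G'\cap g_iK_jg_i^{-1}$ and is pointwise at least the positive spherical unit vector. Define $\tilde f\in\Ind_{G'}^G\Lambda_{L'}$ by
\[
\tilde f(hg_ik)=\Lambda_{L'}(h)u_i,\qquad h\in G',\ k\in K_j,
\]
and by zero outside these double cosets. By Lemma \ref{lem:exp}(1) there is a constant $C$ such that
\[
\abs{\sprod{f(x)}{f(y)}}\le C\,\bigl\langle\tilde f(x),\tilde f(y)\bigr\rangle,\qquad x,y\in G.
\]
Integrating over $G'\backslash G$ gives $\abs{\sprod{\Pi(g)f}f}\le C\langle g\tilde f,\tilde f\rangle$. By induction in stages, $\tilde f$ is a smooth vector of $L^2(G(F)/P'(F))\subset L^2(X)$. Theorem \ref{thm:decay} and Lemma \ref{lem:chh}(1) show that $\Pi$ is $L$-tempered.

Suppose now that $f$ transforms under $\chi_{e,m}$ and that $f(g)\neq0$. Put
\[
\jj=\g'\cap\Ad(g)\kk_{2m},\qquad J=G'\cap gK_{2m}g^{-1}=\exp\jj,\qquad\xi=\varpi^{-3m}\Ad(g)e.
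\]
The group $J$ acts on $f(g)$ by the character $\exp y\mapsto\psi(\tr\xi y)$, the trace being taken in $\g$. The weights of the embedding $G'\hookrightarrow G$ generate the character lattice of a maximal torus of $G'$. Hence the elements of $\jj$ are small for $\pi'$ as soon as $m$ exceeds a bound that does not depend on $g$.

Let $\iota^*:\g\to\g'$ be the adjoint of the inclusion. The annihilator of $\jj$ in $\g'$ is $\iota^*(\Ad(g)\kk_{-2m})$. By \eqref{eq:meets} there is an element $\eta\in\xi+\Ad(g)\kk_{-2m}$ such that $\iota^*\eta\in\Ad(h)\uu_{P'}$ for some $h\in G'(\bar F)$. Then $\eta$ annihilates $\Ad(h)\mathfrak p'$, which is the stabilizer in $\g$ of the point $hP'\in X$. By Theorem \ref{thm:knop}(2), the element $\Ad(g^{-1})\eta$ of $\varpi^{-3m}e+\kk_{-2m}$ lies in $\cone_L$. This proves \eqref{eq:goal} and completes the proof of Theorem \ref{thm:clozel}.

\medskip
We end with two consequences of Theorem \ref{thm:variety}. For $n=r+2k$, let $(H_{r,2k},\psi_r)$ be the Whittaker-symplectic pair that defines the Klyachko model with Whittaker part of size $r$ \cite[\S1]{OS}.

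\begin{corollary}
Let $X$ be a $GL_n$-variety with $X(F)\ne\emptyset$.
\begin{enumerate}
\item The following are equivalent: $L^2(X)$ is tempered; its spectrum contains a generic representation; $U$ acts generically freely on $X$.
\item Let $r$ be the number of blocks of odd size in $L(X)$. Every representation in the spectrum of $L^2(X)$ is $(H_{r,n-r},\psi_r)$-distinguished.
\end{enumerate}
\end{corollary}

\begin{proof}
A representation of Arthur type is tempered if and only if it is generic, and this happens exactly when its $SL(2)$-type is $T$. By Theorem \ref{thm:knop}(1), $L(X)=T$ if and only if $U$ acts generically freely. This gives the first part. By \cite[\S3.6]{OS}, a representation of the form \eqref{eq:tadic} is $(H_{r,n-r},\psi_r)$-distinguished for $r=\sum_{t_i\text{ odd}}d_i$, which is the number of odd parts of its $SL(2)$-type. This gives the second part.
\end{proof}

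\begin{thebibliography}{CHH}

\bibitem[BK1]{BK1} Y. Benoist and T. Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. 17 (2015).

\bibitem[BK2]{BK2} Y. Benoist and T. Kobayashi, \emph{Tempered homogeneous spaces II}, in: Dynamics, Geometry, Number Theory, Univ. of Chicago Press, 2022.

\bibitem[BK3]{BK4} Y. Benoist and T. Kobayashi, \emph{Tempered homogeneous spaces IV}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[BT]{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem[BS]{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[Ca]{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

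\bibitem[Cl]{Cl} L. Clozel, \emph{Combinatorial consequences of Arthur's conjectures and the Burger--Sarnak method}, Int. Math. Res. Not. (2004).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[HO]{HO} B. Harris and Y. Oshima, \emph{On the asymptotic support of Plancherel measures for homogeneous spaces}, Duke Math. J. 173 (2024).

\bibitem[Ho]{Ho} R. Howe, \emph{Wave front sets of representations of Lie groups}, in: Automorphic forms, representation theory and arithmetic (Bombay, 1979), Tata Inst. Fund. Res., 1981.

\bibitem[Kn1]{Kn1} F. Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. 99 (1990).

\bibitem[Kn2]{Kn2} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994).

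\bibitem[LO]{LO} E. Lapid and O. Offen, \emph{Explicit Plancherel formula for the space of symplectic forms}, preprint, 2019.

\bibitem[LR]{LR} E. Lapid and J. Rogawski, \emph{On a result of Venkatesh on Clozel's conjecture}, Contemp. Math. 489 (2009).

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).

\bibitem[Mu]{Mu} S. Mukherjee, \emph{Plancherel decompositions and distinctions for $Sp_{2n}\backslash GL_{2n+1}$ and $P(Sp_{2n})\backslash GL_{2n}$}, arXiv:2610.23737.

\bibitem[OS]{OS} O. Offen and E. Sayag, \emph{Global mixed periods and local Klyachko models for the general linear group}, Int. Math. Res. Not. (2008).

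\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Ta]{Ta} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ti]{Ti} D. Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Encyclopaedia Math. Sci. 138, Springer, 2011.

\bibitem[Va]{Va} S. Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014).

\bibitem[Ve]{Ve} A. Venkatesh, \emph{The Burger--Sarnak method and operations on the unitary dual of $GL(n)$}, Represent. Theory 9 (2005).

\bibitem[Ze]{Ze} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\end{thebibliography}

\end{document}
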